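\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb}

\theoremstyle{definition}
\newtheorem*{definition}{Definition}
\newtheorem*{remark}{Remark}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\numberwithin{equation}{section}

\DeclareMathOperator{\Isom}{Isom}
\DeclareMathOperator{\PSL}{PSL}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\SO}{SO}
\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\Jac}{Jac}
\DeclareMathOperator{\LE}{LE}
\DeclareMathOperator{\wt}{wt}
\DeclareMathOperator{\sgn}{sgn}
\newcommand{\R}{\mathbb R}
\newcommand{\N}{\mathbb N}
\newcommand{\Hyp}{\mathbb H}
\newcommand{\Sph}{\mathbb S}
\newcommand{\Prob}{\mathbb P}
\newcommand{\E}{\mathbb E}

\begin{document}

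\title[Critical entropy and singularity of Furstenberg measures]
{Critical entropy, uniform discreteness, and \\ singularity of Furstenberg measures}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
For a finitely supported Zariski dense probability measure on the isometry group of the
hyperbolic space $\Hyp^{d+1}$, we prove that the Furstenberg measure is singular in the critical case,
where the entropy of the random walk equals $d$ times its drift.
No discreteness, symmetry, or Diophantine condition is assumed.
For $\PSL_2(\R)$ and matrices with algebraic entries, this was the last undecided case of the problem of absolute
continuity, and it follows that the Furstenberg measure is absolutely continuous if and only if
the entropy is strictly greater than twice the Lyapunov exponent.
\end{abstract}

\maketitle

\section{Introduction}
A probability measure $\mu$ on $\PSL_2(\R)$ whose support generates a Zariski dense subgroup has a unique
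stationary probability measure $\nu$ on the circle, called the Furstenberg measure.
It is either absolutely continuous or singular with respect to the Lebesgue measure.
To decide which alternative holds for a finitely supported $\mu$ is the projective counterpart of the classical problem
on Bernoulli convolutions. Kaimanovich and Le Prince \cite{KL} conjectured that $\nu$ is always singular,
but absolutely continuous examples were found by B\'ar\'any, Pollicott, and Simon \cite{BPS} and by Bourgain \cite{Bou}
(see also \cite{BQ2,Ki}).

The answer is now known to depend mainly on the entropy $h$ of the random walk and its Lyapunov exponent $\chi$.
If $h<2\chi$, then $\nu$ has dimension less than one; this goes back to Ledrappier \cite{Le}.
Suppose that $\mu$ has exponential separation, that is, there is $c>0$ such that
distinct products of $n$ elements of the support are at distance at least $c^n$
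for all large $n$. This holds whenever the matrices have algebraic entries.
Then $\dim \nu=\min\{1,h/2\chi\}$ by Hochman and Solomyak \cite{HS}, and the following theorem
was obtained in the recent preprint \cite{AC}.

\begin{theorem}\label{known}
Let $\mu$ be a finitely supported Zariski dense probability measure on $\PSL_2(\R)$ with exponential separation.
If $h>2\chi$, then the Furstenberg measure is absolutely continuous.
\end{theorem}

The critical case $h=2\chi$ is left open in \cite{AC}. The dimension cannot decide it, because $\dim \nu=1$ there.
It also contains the singularity conjecture for Fuchsian groups, since $h \leq 2\chi$ for every
$\mu$ that generates a discrete group. For non-cocompact lattices, that conjecture goes back to the work of
Guivarc'h and Le Jan \cite{GLJ}; the cocompact case was settled only in 2026, by Kosenko and Tiozzo \cite{KT} and by
B\'enard \cite{Be}. Bogachev \cite{Bog} then treated a class of lattices in higher dimensions,
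which includes the closed hyperbolic $3$-manifold groups.

In this paper, we settle the critical case for all finitely supported Zariski dense measures,
and we do so on the real hyperbolic space $\Hyp^{d+1}$ of any dimension.
The drift of the random walk in $\Hyp^{d+1}$ is denoted by $\ell$; for $d=1$, we have $\ell=2\chi$.
Our main result, proved in Section \ref{sec7}, is as follows.

\begin{theorem}\label{i-main}
Let $\mu$ be a finitely supported Zariski dense probability measure on $\Isom^+(\Hyp^{d+1})$, $d \geq 1$.
If $h \leq d\ell$, then the Furstenberg measure is singular with respect to the Lebesgue measure on $\Sph^d$.
\end{theorem}

The group generated by the support may be dense, and the support need not generate it as a semigroup.
The hypotheses that remain are essential. The maps $x/2$ and $(x+1)/2$ with equal weights have critical entropy and
an absolutely continuous stationary measure, and Furstenberg \cite{Fu} constructed infinitely supported
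measures on lattices for which $\nu$ is the Lebesgue measure.

Together with the results quoted above, Theorem \ref{i-main} completes the classification in dimension one
under exponential separation.

\begin{theorem}\label{i-criterion}
Let $\mu$ be a finitely supported Zariski dense probability measure on $\PSL_2(\R)$ with exponential separation.
Then the Furstenberg measure is absolutely continuous if and only if $h>2\chi$.
It is singular and of dimension one if and only if $h=2\chi$.
\end{theorem}

The proof of Theorem \ref{i-main} has two independent parts. Let $S$ be the semigroup generated by the support of $\mu$
and the identity $e$. We call $S$ uniformly discrete if $e$ is an isolated point of $S^{-1}S$.
This is the analog of the weak separation condition for self-similar sets \cite{LN}, and it does not require
the group generated by $S$ to be discrete.
The first part is valid in every semisimple group, where $d\ell$ is replaced with the rate $\Lambda$ at which
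the random walk contracts volume on the flag manifold.

\begin{theorem}\label{i-discrete}
Let $\mu$ be a finitely supported Zariski dense probability measure on a connected linear semisimple Lie group.
If the Furstenberg measure is absolutely continuous and $h \leq \Lambda$, then $S$ is uniformly discrete.
\end{theorem}

This resembles the theorem of Schief \cite{Sc} that a self-similar set of positive measure in its
similarity dimension satisfies the open set condition. Our semigroup may have arbitrary relations, however, and
the mechanism is non-amenability. When $S$ is a group, the statement can be deduced from the entropy
criterion of Kaimanovich and Vershik \cite{KV} and the theorems of Carri\`ere and Ghys \cite{CG} and Zimmer \cite{Z}
on amenable actions of non-discrete subgroups.
In Section \ref{sec3}, we give a local form of this argument that applies to semigroups.

\begin{theorem}\label{i-singular}
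Let $\mu$ be a finitely supported Zariski dense probability measure on $\Isom^+(\Hyp^{d+1})$.
If $S$ is uniformly discrete, then the Furstenberg measure is singular.
\end{theorem}

Here we play the finite range of the walk against the kernel $|\zeta-\xi|^{-2d}$, in the spirit of
the recent work on lattices. We use no result from that work, and we do not use
the Green metric or the Ancona inequalities, which are not at our disposal for a semigroup.

The idea is as follows. If $\nu$ is absolutely continuous, then the hitting measure of a walk that starts
in the remote past, near a point $\xi \in \Sph^d$, is asymptotically proportional to $|\zeta-\xi|^{-2d}d\zeta$.
We take $k$ such walks and test their hitting measures against $k$ functions on a disk of radius $e^{-T}$.
The Taylor expansion of the kernel shows that the resulting determinant is at least $\exp(-Ck^{1+1/d}T)$.
By an identity of Fomin \cite{Fo}, only walks with disjoint loop erasures contribute to this determinant.
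A uniformly discrete set leaves too little room for $k$ disjoint paths near the geodesic that leads to the disk.
The paths must therefore travel far from it, where progress is exponentially slow, and the determinant is
much smaller than the lower bound. The high cost of such detours is familiar from the work of
Gou\"ezel and Lalley \cite{GL}.

Section \ref{sec2} collects the basic estimates. Section \ref{sec4} studies walks from the remote past,
and in particular shows that different pasts give access to almost the same positions along a typical geodesic.
The two bounds for the determinant are proved in Section \ref{sec5} and compared in Section \ref{sec6}.

\section{Preliminaries}\label{sec2}

In this section, we fix the notation and derive some estimates from standard facts on random matrix products.

\subsection{Random walks and the Furstenberg measure}\label{2.1}
Let $G$ be a connected linear semisimple Lie group, regarded as the identity component of a real algebraic group,
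and let $\mu$ be a finitely supported probability measure on $G$. We denote by $\Gamma$ the group generated by
$\supp \mu$, and by $S$ the semigroup generated by $\supp \mu$ and $e$. We always assume that $\mu$ is
{\it Zariski dense}, meaning that $\Gamma$ is Zariski dense in $G$.

Let $g_1,g_2,\ldots$ be independent with law $\mu$, and set $w_n=g_1 \cdots g_n$ and $w_0=e$.
The {\it entropy} of the random walk is
$$
h=\lim_{n \to \infty} \frac{H_n}{n}, \qquad H_n=-\sum_{x \in \Gamma} \mu^{*n}(x) \log \mu^{*n}(x).
$$
We write $g\nu$ for the push-forward of a measure $\nu$ by $g$, and $\Vert \cdot \Vert$ for the total variation norm.

Let $P$ be a minimal parabolic subgroup. There is a unique probability measure $\nu$ on $G/P$ with
$\nu=\sum_g \mu(g)\,g\nu$, the {\it Furstenberg measure}. Almost surely, $w_n\nu$ converges to the
Dirac measure at a point $\eta$, whose law is $\nu$ (see \cite{BQ1}). For every $n$, the point $w_n^{-1}\eta$ has law $\nu$
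and is independent of $w_n$.

Let $\sigma$ be the probability measure on $G/P$ invariant under a maximal compact subgroup, and let
$\Jac_g$ be the Jacobian of $g$ with respect to $\sigma$. The absolutely continuous part of $\nu$ is stationary,
so $\nu$ is either absolutely continuous or singular. The {\it volume contraction rate} is
$$
\Lambda=-\sum_g \mu(g) \int \log \Jac_g \,d\nu.
$$

\subsection{The hyperbolic space}\label{2.2}
Except in Section \ref{sec3} and Corollary \ref{dense}, we take $G=\Isom^+(\Hyp^{d+1})=\SO^+(d+1,1)$.
Then $G/P$ is the boundary $\Sph^d$ of the unit ball model, whose center is denoted by $o$.
We write $\dist$ for the hyperbolic distance and $|\cdot|$ for the Euclidean norm.
For $\zeta,\zeta' \in \Sph^d$, the conformal derivative of $g \in G$ satisfies
\begin{equation}\label{derivative}
|g'(\zeta)|=\frac{1-|g^{-1}o|^2}{|\zeta-g^{-1}o|^2}, \qquad
|g\zeta-g\zeta'|^2=|g'(\zeta)|\,|g'(\zeta')|\,|\zeta-\zeta'|^2,
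\end{equation}
and $\Jac_g=|g'|^d$. The {\it drift} is $\ell=\lim \dist(o,w_no)/n$. We also set
$$
J=\max\,\{\dist(o,go) \mid g \in \supp \mu\}.
$$

The following facts are due to Furstenberg, Guivarc'h, and Le Page. They can be found in Benoist and Quint \cite{BQ1};
see in particular Chapters 13 and 14 for (2) and (3).

\begin{proposition}\label{standard}
There are constants $C,c,\alpha>0$ for which the following hold:
\begin{enumerate}
\item $\ell>0$, $\Lambda=d\ell$, and $w_no \to \eta$ almost surely;
\item $\Prob(\dist(o,w_no) \leq \ell n/2) \leq Ce^{-cn}$ for every $n$;
\item every ball of radius $s$ in $\Sph^d$ has $\nu$-measure at most $Cs^\alpha$.
\end{enumerate}
\end{proposition}

The Zariski closure of $\supp \nu$ is mapped into itself by $S$, and hence by the Zariski closure of $S$,
which is a group containing $G$. Thus $\supp \nu$ is Zariski dense in $\Sph^d$.
All these statements apply equally to the reflected measure $\check \mu(g)=\mu(g^{-1})$ and its
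Furstenberg measure $\check \nu$.

The {\it walk from $x \in \Gamma$} is $X_n=xw_n$. Its limit $X_\infty=\lim X_no$ has law $x\nu$.

\subsection{Uniformly discrete semigroups}
The following definition is used for every group $G$ as in Subsection \ref{2.1}.

\begin{definition}
The semigroup $S$ is {\it uniformly discrete} if there is a neighborhood $U$ of $e$ in $G$ such that
$S^{-1}S \cap U=\{e\}$.
\end{definition}

Suppose that this holds in $\Isom^+(\Hyp^{d+1})$, and let $\Sigma$ be any set with $\Sigma^{-1}\Sigma \subset S^{-1}S$.
If $V$ is a compact neighborhood of $e$ with $VV^{-1} \subset U$, then the sets $yV$ $(y \in \Sigma)$ are disjoint.
Comparing Haar measures, we find $C_0$ depending only on $S$ such that
\begin{equation}\label{count}
\#\{y \in \Sigma \mid \dist(yo,z) \leq s\} \leq C_0e^{ds} \qquad (z \in \Hyp^{d+1},\ s \geq 0).
\end{equation}

\subsection{Coordinates along a geodesic}\label{2.4}
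Given $\eta \in \Sph^d$, we identify $\Hyp^{d+1}$ with the upper half-space $\R^d \times (0,\infty)$
so that $\eta=0$ and $o=(0,1)$. We call these the {\it coordinates at $\eta$}.
Let $A$ be the geodesic line through $o$ and $\eta$, and set
\begin{align*}
\beta(z)&=-\log|z|, & r(z)&=\dist(z,A),\\
p_t&=(0,e^{-t}) \in A, & D_t&=\{\zeta \in \R^d \mid |\zeta| \leq e^{-t}\}.
\end{align*}
The point of $A$ nearest to $z$ is $p_{\beta(z)}$, and $D_t$ is the boundary at infinity of the half-space
$\{\beta \geq t\}$. For $x \in G$, we abbreviate $\beta(xo)$ and $r(xo)$ to $\beta(x)$ and $r(x)$.

The hyperbolic norm of the gradient of $\beta$ is $1/\cosh r$. Hence, with $C_1=2Je^J$,
\begin{equation}\label{slow}
|\beta(xg)-\beta(x)| \leq \min\{J,\,C_1e^{-r(x)}\} \qquad (x \in G,\ g \in \supp \mu).
\end{equation}

\subsection{Hitting estimates}
The constants in this subsection depend only on $\mu$. In particular, they do not depend on the point
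at which the coordinates are taken.

\begin{lemma}\label{shadow}
There are $t_0>0$ and $C>0$ such that, for all $x \in G$ and $t \in \R$,
\begin{enumerate}
\item if $\beta(x) \geq t$, then $x\nu(D_{t-t_0}) \geq 1/2$;
\item if $\beta(x) \leq t$, then $x\nu(D_{t+1}) \leq Ce^{-\alpha \dist(xo,p_t)}$.
\end{enumerate}
\end{lemma}

\begin{proof}
A half-space at distance $s>0$ from $o$ is seen from $o$ with angular radius at most $2e^{-s}$.
By Proposition \ref{standard} (3), the boundary at infinity of a half-space at distance $s$ from $xo$
therefore has $x\nu$-measure at most $Ce^{-\alpha s}$.
In (1), the half-space $\{\beta \leq t-t_0\}$ is at distance at least $t_0$ from $xo$,
so any large $t_0$ will do.

In (2), put $u=t-\beta(x) \geq 0$, and let $s$ be the distance from $xo$ to $\{\beta \geq t+1\}$.
Hyperbolic trigonometry gives
$$
\sinh s=\cosh r(x)\,\sinh(u+1) \geq \cosh r(x)\,\cosh u=\cosh \dist(xo,p_t).
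$$
Thus $s \geq \dist(xo,p_t)$, and the assertion follows.
\end{proof}

The next estimate says that a long stay outside a half-space is unlikely for a walk that ends well inside it.
Its uniformity in the starting point is important for us.

\begin{proposition}\label{moment}
There are $\theta>0$ and $C>0$ with the following property.
Let $X_n$ be the walk from $x$, where $\beta(x) \leq T$, and let $N$ be the number of times $n \geq 0$ with
$\beta(X_n) \leq T$. Then
$$
\E\big[e^{\theta N};\ X_\infty \in D_{T+1}\big] \leq C.
$$
\end{proposition}

\begin{proof}
Let $E_n$ be the event that $\beta(X_n) \leq T$ and $X_\infty \in D_{T+1}$.
If $\dist(xo,p_T) \geq \ell n/4$, then $\Prob(E_n) \leq Ce^{-\alpha \ell n/4}$ by Lemma \ref{shadow} (2).
Otherwise, we have $\dist(o,w_no) \leq \ell n/2$ or $\dist(X_no,p_T) \geq \ell n/4$.
The first event is controlled by Proposition \ref{standard} (2). The intersection of the second with $E_n$
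is controlled by the Markov property at time $n$ and Lemma \ref{shadow} (2).
In all cases, $\Prob(E_n) \leq C'e^{-c'n}$ with $C',c'>0$ depending only on $\mu$.

If $N>n$ and $X_\infty \in D_{T+1}$, then $E_j$ occurs for some $j \geq n$.
The assertion follows with $\theta=c'/2$.
\end{proof}

\section{Critical entropy and uniform discreteness}\label{sec3}

In this section, $G$ is any group as in Subsection \ref{2.1}, and we prove Theorem \ref{i-discrete}.
We show that the convolution powers of $\mu$ are almost invariant under all elements of $S^{-1}S$ close to $e$,
and that this prevents such elements from accumulating at $e$.

We denote the mutual information by $I(\,\cdot\,;\,\cdot\,)$. The first lemma is the well-known computation of
the Furstenberg entropy of an absolutely continuous stationary measure.

\begin{lemma}\label{information}
If $\nu=\phi\,\sigma$ is absolutely continuous, then $I(w_j;\eta)=j\Lambda$ for every $j \geq 1$.
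\end{lemma}

\begin{proof}
Put $\eta'=w_j^{-1}\eta$. Given $w_j=x$, the law of $\eta$ is $x\nu$. Hence $I(w_j;\eta)$ is the mean of
$$
\log \frac{d(w_j\nu)}{d\nu}(\eta)=-\log \Jac_{w_j}(\eta')+\big(\log \phi(\eta')-\log \phi(\eta)\big),
$$
which is integrable because $w_j$ takes finitely many values.
The first term on the right is bounded, and its mean is $j\Lambda$ by the chain rule and stationarity.
The term in parentheses is therefore integrable. If we truncate $\log \phi$ at $\pm M$, then its absolute value
does not increase and its mean becomes zero, as $\eta$ and $\eta'$ have the same law.
Letting $M \to \infty$, we conclude by dominated convergence that its mean is zero.
\end{proof}

The next proposition follows the argument of Kaimanovich and Vershik \cite{KV}.

\begin{proposition}\label{variation}
Assume that $\nu$ is absolutely continuous, $h \leq \Lambda$, and $\mu(e)>0$. Then, for every $g \in S^{-1}S$,
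$$
\lim_{n \to \infty} \Vert g\mu^{*n}-\mu^{*n} \Vert=\Vert g\nu-\nu \Vert.
$$
\end{proposition}

\begin{proof}
Write $g=x^{-1}y$ with $x,y \in S$. Since $\mu(e)>0$, there is $j \geq 1$ such that $x,y \in \supp \mu^{*j}$.
Let $\mathcal T_n$ be the $\sigma$-algebra generated by $w_n,w_{n+1},\ldots$, and let $\mathcal T=\bigcap_n \mathcal T_n$.
By the Markov property,
$$
I(w_j;\mathcal T_n)=I(w_j;w_n)=H_n-H_{n-j} \qquad (n \geq j).
$$
The left-hand side converges to $I(w_j;\mathcal T)$ by the reverse martingale theorem, and the Ces\`aro means of the
right-hand side converge to $jh$. Thus $I(w_j;\mathcal T)=jh$.

The point $\eta$ is $\mathcal T$-measurable. By Lemma \ref{information}, the conditional mutual information
$I(w_j;\mathcal T \mid \eta)$ equals $jh-j\Lambda \leq 0$, and so it vanishes.
This means that $\Prob(w_j=x \mid \mathcal T)=\Prob(w_j=x \mid \eta)$ almost surely. Consequently,
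$$
\frac{(x\mu^{*(n-j)})(w_n)}{\mu^{*n}(w_n)}=\frac{\Prob(w_j=x \mid \mathcal T_n)}{\mu^{*j}(x)}
\longrightarrow \frac{\Prob(w_j=x \mid \eta)}{\mu^{*j}(x)}=\frac{d(x\nu)}{d\nu}(\eta)
$$
in $L^1$, and the same holds for $y$. Both $x\mu^{*(n-j)}$ and $y\mu^{*(n-j)}$ are carried by $\supp \mu^{*n}$.
Taking the $L^1$-norm of the difference, we obtain
$\Vert x\mu^{*(n-j)}-y\mu^{*(n-j)} \Vert \to \Vert x\nu-y\nu \Vert$, which is the assertion.
\end{proof}

We combine this with the uniform Tits alternative of Breuillard \cite{Br},
which strengthens a theorem of Breuillard and Gelander \cite{BG}.

\begin{theorem}\label{tits}
For every $n$, there is $M \in \N$ with the following property. If a finite symmetric set $F \subset \GL_n(\R)$
containing $e$ generates a group that is not virtually solvable, then $F^M$ contains two elements
that freely generate a free group.
\end{theorem}

\begin{proof}[Proof of Theorem \ref{i-discrete}]
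Replacing $\mu$ with $(\delta_e+\mu)/2$ does not change $S$ or $\nu$, and it halves $\Lambda$.
It also halves $h$, because the entropy of $\sum_j 2^{-n}\binom{n}{j}\mu^{*j}$ differs from
$\sum_j 2^{-n}\binom{n}{j}H_j$ by at most $\log(n+1)$. We may therefore assume that $\mu(e)>0$.

Let $M$ be given by Theorem \ref{tits} for a faithful linear representation of $G$.
Since $\nu$ is absolutely continuous and $G$ acts continuously on $L^1(\sigma)$, the set
$$
U=\{g \in G \mid \Vert g\nu-\nu \Vert<1/M\}
$$
is a symmetric neighborhood of $e$.

We claim that every finite symmetric set $F \subset S^{-1}S \cap U$ containing $e$ generates a virtually solvable group.
Otherwise, $F^M$ contains free generators $b_1,b_2$. By Proposition \ref{variation}, the measure $p=\mu^{*n}$ for a large $n$
satisfies $\Vert gp-p \Vert<1/M$ for all $g \in F$, and hence $\Vert b_ip-p \Vert<1$ for $i=1,2$.
As $\langle b_1,b_2 \rangle$ acts freely on $\Gamma$, there are four disjoint sets $B_i^\pm \subset \Gamma$ with
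$b_i(\Gamma \setminus B_i^-)=B_i^+$. It follows that
$$
p(B_i^+)+p(B_i^-) \geq 1-\tfrac12 \Vert b_ip-p \Vert>\tfrac12 \qquad (i=1,2),
$$
which is absurd. This proves the claim.

The group generated by $S^{-1}S \cap U$ thus has no non-abelian free subgroup, and it is virtually solvable
by the Tits alternative. The Lie algebra $\mathfrak h$ of its closure is therefore solvable.

Suppose now that there are $y_n \in S^{-1}S \setminus \{e\}$ with $y_n \to e$. We write $y_n=\exp Y_n$ with $Y_n \to 0$,
and we may assume that $Y_n/|Y_n|$ converges to some $Y \neq 0$. For each $s \in S$, the conjugate $s^{-1}y_ns$
belongs to $S^{-1}S$, and it belongs to $U$ for large $n$. By the usual description of the Lie algebra of a closed subgroup,
$\Ad(s^{-1})Y \in \mathfrak h$.
The linear span of these vectors is finite-dimensional and is mapped into itself by $\Ad(S^{-1})$, so it is invariant under
$\Ad(\Gamma)$. By Zariski density, it is an ideal of the Lie algebra of $G$.
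This ideal is non-zero and solvable, contrary to semisimplicity.
\end{proof}

\section{Random walks from the remote past}\label{sec4}

We return to $G=\Isom^+(\Hyp^{d+1})$. A {\it past} is a sequence $\omega=(g_{-1},g_{-2},\ldots)$ of independent
elements with law $\mu$, independent of $g_1,g_2,\ldots$. We set
$$
a_0=e, \qquad a_n=g_{-n} \cdots g_{-1}, \qquad S_\omega=\bigcup_{n \geq 0} a_n^{-1}S.
$$
The sequence $a_n^{-1}$ is a random walk with step law $\check \mu$, so $a_n^{-1}o$ converges almost surely to
a point $\xi(\omega)$ with law $\check \nu$.

The union defining $S_\omega$ is increasing. Hence $S \subset S_\omega$ and $S_\omega^{-1}S_\omega=S^{-1}S$.
The walk from $a_n^{-1}$ never leaves $S_\omega$. We first identify the limit of its hitting measure.

\begin{proposition}\label{blowup}
Assume that $\nu=\phi\,\sigma$ is absolutely continuous. For almost every $\omega$, there are integers $n_l \to \infty$
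and numbers $c_l>0$ such that
$$
c_l\,a_{n_l}^{-1}\nu \longrightarrow |\zeta-\xi(\omega)|^{-2d}\,d\sigma(\zeta) \qquad (l \to \infty)
$$
in total variation on every compact subset of $\Sph^d \setminus \{\xi(\omega)\}$.
\end{proposition}

\begin{proof}
For $g \in G$ and $\varepsilon>0$, put $s(g)=1-|g^{-1}o|^2$ and
\begin{align*}
E_\varepsilon(g)&=\{\zeta \in \Sph^d \mid |\zeta-g^{-1}o| \geq \varepsilon\},\\
\Delta_\varepsilon(g)&=\inf_{b>0} \int_{E_\varepsilon(g)} |b\,\phi(g\zeta)-1|\,d\sigma(\zeta).
\end{align*}
By \eqref{derivative}, we have $|g'| \geq s(g)/4$, and the diameter of $gE_\varepsilon(g)$ is at most $2s(g)/\varepsilon^2$.

Let $s_n=s(w_n)$. On the event that $w_n^{-1}\eta \in E_\varepsilon(w_n)$, a change of variables gives
$$
\int_{E_\varepsilon(w_n)} |\phi(w_n\zeta)-\phi(\eta)|\,d\sigma(\zeta)
\leq \Big(\frac{4}{s_n}\Big)^d \int_{|\zeta-\eta| \leq 2s_n/\varepsilon^2} |\phi(\zeta)-\phi(\eta)|\,d\sigma(\zeta).
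$$
Almost surely, $s_n \to 0$ and $\eta$ is a Lebesgue point of $\phi$ with $\phi(\eta)>0$.
Thus the right-hand side tends to $0$. Since $w_n^{-1}\eta$ has law $\nu$ and is independent of $w_n$,
the above event fails with probability at most $C\varepsilon^\alpha$. Therefore
$$
\limsup_{n \to \infty} \Prob(\Delta_\varepsilon(w_n) \geq \varepsilon) \leq C\varepsilon^\alpha.
$$

The elements $a_n$ and $w_n$ have the same law. Let $\varepsilon_l=2^{-l}$. By the Borel--Cantelli lemma,
we can choose $n_l \to \infty$ so that, almost surely, $\Delta_{\varepsilon_l}(a_{n_l})<\varepsilon_l$ for all large $l$.
Then there are $b_l>0$ such that $b_l\,\phi \circ a_{n_l} \to 1$ in $L^1$ on every compact set that omits $\xi(\omega)$.
The density of $a^{-1}\nu$ is
$$
\phi(a\zeta)\,s(a)^d\,|\zeta-a^{-1}o|^{-2d},
$$
so the assertion holds with $c_l=b_l\,s(a_{n_l})^{-d}$.
\end{proof}

If $S$ is a group, then $S_\omega=S$. In general, $S_\omega$ depends on $\omega$, and walks with different pasts could
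conceivably avoid each other by using different sets of positions. The next proposition excludes this along
a typical geodesic. Its proof is an averaged form of the device, used by Schief \cite{Sc}, of choosing
a word with the largest number of neighbors.

We take the coordinates at the random point $\eta=\lim w_no$. For $R,T>0$, let
$$
Z_{R,T}(\omega)=\#\{y \in S_\omega \setminus S \mid 0 \leq \beta(y) \leq T,\ r(y) \leq R\}.
$$

\begin{proposition}\label{memory}
Assume that $S$ is uniformly discrete. For every $R>0$, the ratio $Z_{R,T}(\omega)/T$ tends to $0$ in probability
as $T \to \infty$, with respect to the joint law of $\omega$ and $(w_n)$.
\end{proposition}

\begin{proof}
Fix $\rho>0$, and let $B=\{g \in G \mid \dist(o,go) \leq R+J+\rho\}$. We call an integer $j \geq 0$ {\it bad} if
$$
r(w_j)>\rho \qquad \text{or} \qquad w_j^{-1}S_\omega \cap B \neq w_j^{-1}S \cap B.
$$

If $r(w_j)>\rho$, then the geodesic line through $w_j^{-1}o$ and $w_j^{-1}\eta$ lies in a half-space at distance $\rho$
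from $o$. These two points then subtend an angle of at most $4e^{-\rho}$ at $o$.
By independence and Proposition \ref{standard} (3), this has probability at most $Ce^{-\alpha\rho}$.

For the second condition, we put
$$
u_j=\E\,\#(w_j^{-1}S \cap B)=\E\,\#(a_j^{-1}S \cap B).
$$
This sequence increases to $u_\infty=\E\,\#(S_\omega \cap B)$, which is finite by \eqref{count}.
The set $w_j^{-1}S_\omega$ contains $w_j^{-1}S$, and it has the same law as $S_\omega$, because it is the set attached to
the past $(g_j,\ldots,g_1,g_{-1},g_{-2},\ldots)$. The second condition therefore has probability at most $u_\infty-u_j$,
which tends to $0$. Thus the number $Q_n$ of bad integers $j \leq n$ satisfies
\begin{equation}\label{bad}
\limsup_{n \to \infty} \E\,Q_n/n \leq Ce^{-\alpha\rho}.
\end{equation}

Let $n=\lceil 3T/\ell \rceil$. We have $|\beta(w_n)| \geq \dist(o,w_no)-r(w_n)$, and $\beta(w_n) \to +\infty$ almost surely.
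By Proposition \ref{standard} (2) and the above estimate for $r(w_n)$, the probability that $\beta(w_n) \geq T$ tends to $1$.
Assume that this inequality holds, and let $y$ be counted by $Z_{R,T}(\omega)$.
By \eqref{slow}, there is $j \leq n$ with $|\beta(w_j)-\beta(y)| \leq J$.
If $r(w_j) \leq \rho$, then $w_j^{-1}y \in B$. Hence $j$ is bad in either case.

The points $yo$ that lead to the same $j$ lie within distance $R+J$ of $p_{\beta(w_j)}$.
By \eqref{count}, we obtain $Z_{R,T}(\omega) \leq C_0e^{d(R+J)}Q_n$. The factor in front of $Q_n$ does not depend on $\rho$,
and $\rho$ is arbitrary in \eqref{bad}. The assertion follows from Markov's inequality.
\end{proof}

\section{Determinants of hitting measures}\label{sec5}

Throughout this section, we use the coordinates at a fixed point of $\Sph^d$.
We bound from above a determinant formed from $k$ hitting measures,
and from below the same determinant formed from the limit measures of Proposition \ref{blowup}.

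A {\it path} is a finite sequence $\gamma=(y_0,\ldots,y_n)$ in $\Gamma$ with $y_{j-1}^{-1}y_j \in \supp \mu$ for all $j$.
Erasing its loops in the order in which they appear, we obtain a self-avoiding path $\LE(\gamma)$ with the same endpoints.
For $0<q<1$, we set
$$
\wt(\gamma)=\prod_{j=1}^n q\,\mu(y_{j-1}^{-1}y_j), \qquad
W_q(x,y)=\sum_{\gamma:\,x \to y} \wt(\gamma)=\sum_{n \geq 0} q^n \mu^{*n}(x^{-1}y).
$$
The following is the identity of Fomin \cite[Theorem 6.1]{Fo}. All sums in it converge absolutely because $q<1$.

\begin{theorem}\label{fomin}
For distinct $x_1,\ldots,x_k \in \Gamma$ and distinct $y_1,\ldots,y_k \in \Gamma$,
$$
\det\big(W_q(x_i,y_j)\big)=\sum_{\pi} \sgn(\pi) \sum_{\gamma_1,\ldots,\gamma_k} \wt(\gamma_1) \cdots \wt(\gamma_k).
$$
Here $\pi$ runs over the permutations of $\{1,\ldots,k\}$, and the inner sum is taken over paths $\gamma_i$ from
$x_i$ to $y_{\pi(i)}$ such that $\gamma_j$ has no vertex in common with $\LE(\gamma_i)$ whenever $i<j$.
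\end{theorem}

We use only the fact that the loop erasures in each term are pairwise disjoint.
Let $t_0$ and $\theta$ be the constants of Lemma \ref{shadow} and Proposition \ref{moment}.

\begin{proposition}\label{upper}
Let $T \geq t+J$ and $L>0$, and let $x_1,\ldots,x_k \in \Gamma$ satisfy $\beta(x_i)<t$.
Assume that any $k$ pairwise disjoint self-avoiding paths that start at $x_1,\ldots,x_k$ and end in $\{\beta>T\}$
have altogether at least $L$ vertices in $\{t \leq \beta \leq T\}$.
Then, for continuous functions $f_1,\ldots,f_k$ on $\R^d$ with $|f_j| \leq 1$ and support in $D_{T+1}$,
$$
\Big|\det\Big(\int f_j\,d(x_i\nu)\Big)\Big| \leq k!\,C^k e^{-\theta L} \prod_{i=1}^k x_i\nu(D_{t-t_0}),
$$
where $C$ depends only on $\mu$.
\end{proposition}

\begin{proof}
We may assume that the $x_i$ are distinct. We extend $f_j$ continuously to the closed upper half-space
so that $|f_j| \leq 1$ and $f_j(z)=0$ for $|z| \geq e^{-T-1}$.
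Let $X^1,\ldots,X^k$ be independent walks from $x_1,\ldots,x_k$, and let $N_i$ be the number of times $n$ with
$t \leq \beta(X^i_n) \leq T$. Independently, we take independent times $\tau_1,\ldots,\tau_k$ with
$\Prob(\tau_i=n)=(1-q)q^n$. By multilinearity,
$$
\det\big(\E f_j(X^i_{\tau_i}o)\big)
=(1-q)^k \sum_{y_1,\ldots,y_k \in \Gamma} f_1(y_1o) \cdots f_k(y_ko)\,\det\big(W_q(x_i,y_j)\big).
$$

The probability that $X^i$, stopped at time $\tau_i$, is a given path $\gamma$ from $x_i$ equals $(1-q)\wt(\gamma)$.
By Theorem \ref{fomin}, the absolute value of the above expression is therefore at most $k!$ times the probability that
all the stopped walks end in $\{\beta \geq T+1\}$ and have pairwise disjoint loop erasures.
On this event, $N_1+\cdots+N_k \geq L$ by assumption. Thus
$$
\big|\det\big(\E f_j(X^i_{\tau_i}o)\big)\big|
\leq k!\,\Prob\Big(\sum_i N_i \geq L,\ \beta(X^i_{\tau_i}) \geq T+1 \text{ for all } i\Big).
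$$
Now let $q \to 1$. The entries on the left converge to $\int f_j\,d(x_i\nu)$.
If $X^i_\infty \notin D_{T+1}$, then $\beta(X^i_n)<T+1$ for all large $n$. Hence
\begin{align*}
\Big|\det\Big(\int f_j\,d(x_i\nu)\Big)\Big|
&\leq k!\,\Prob\Big(\sum_i N_i \geq L,\ X^i_\infty \in D_{T+1} \text{ for all } i\Big)\\
&\leq k!\,e^{-\theta L} \prod_{i=1}^k \E\big[e^{\theta N_i};\ X^i_\infty \in D_{T+1}\big].
\end{align*}

Let $\kappa_i$ be the first time $n$ with $\beta(X^i_n) \geq t$. It is finite if $X^i_\infty \in D_{T+1}$, and
$\beta(X^i_{\kappa_i}) \leq t+J \leq T$. We apply the strong Markov property at $\kappa_i$ twice,
first with Proposition \ref{moment} and then with Lemma \ref{shadow} (1). This gives
$$
\E\big[e^{\theta N_i};\ X^i_\infty \in D_{T+1}\big] \leq C\,\Prob(\kappa_i<\infty) \leq 2C\,x_i\nu(D_{t-t_0}),
$$
as required.
\end{proof}

For the lower bound, we show that the kernel $|\zeta|^{-2d}$ satisfies no linear differential equation with
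constant coefficients.

\begin{proposition}\label{lower}
Let $\Xi \subset \R^d \setminus \{0\}$ be Zariski dense in $\R^d$, let $m \in \N$, and put $k=\binom{m+d}{d}$.
There are $\xi_1,\ldots,\xi_k \in \Xi$ and $c>0$ with the following property. For every sufficiently large $T$,
there are continuous functions $f_1,\ldots,f_k$ with $|f_j| \leq 1$ and support in $D_{T+1}$ such that
$$
\Big|\det\Big(\int_{\R^d} \frac{f_j(\zeta)}{|\zeta-\xi_i|^{2d}}\,d\zeta\Big)\Big| \geq c\,e^{-k(m+d)T}.
$$
\end{proposition}

\begin{proof}
Let $K(\zeta)=|\zeta|^{-2d}$. The real polynomials $p$ with $p(\partial)K=0$ on $\R^d \setminus \{0\}$ form an ideal.
It is invariant under the orthogonal group, and it is homogeneous because $K$ is homogeneous.
If it contained a non-zero homogeneous polynomial $p$ of degree $n$, it would contain the average of $p^2$ over
the orthogonal group, which is a positive multiple of $|\zeta|^{2n}$. However, the powers of the Laplacian satisfy
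$$
\Delta^nK=\prod_{j=0}^{n-1}(2d+2j)(d+2j+2) \cdot |\zeta|^{-2d-2n} \neq 0.
$$
Hence the ideal is zero.

For $p \neq 0$, the non-zero rational function $\xi \mapsto (p(\partial)K)(-\xi)$ cannot vanish on all of $\Xi$.
By duality, the Taylor polynomials of degree $m$ at $0$ of the functions $K(\,\cdot-\xi)$, $\xi \in \Xi$, span
the space of all polynomials of degree at most $m$. This space has dimension $k$.
Let $v_1,\ldots,v_k$ be its basis of monomials. We can choose $\xi_1,\ldots,\xi_k \in \Xi$ such that
$$
K(\zeta-\xi_i)=\sum_{n=1}^k B_{in}v_n(\zeta)+O(|\zeta|^{m+1}) \qquad (\zeta \to 0)
$$
with an invertible matrix $B$.

Let $\psi(\zeta)=\max\{1-|\zeta|,0\}$ and $\varepsilon=e^{-T-1}$, and define
$f_j(\zeta)=(v_j\psi)(\zeta/\varepsilon)$. The Gram matrix $M=(\int v_nv_j\psi\,d\zeta)$ is invertible.
Let $E_\varepsilon$ be the diagonal matrix with entries $\varepsilon^{\deg v_n}$. The matrix in the statement is
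$$
\varepsilon^d\big(BE_\varepsilon M+O(\varepsilon^{m+1})\big)=\varepsilon^d\big(B+O(\varepsilon)\big)E_\varepsilon M.
$$
Since $\det E_\varepsilon \geq \varepsilon^{km}$, the assertion follows.
\end{proof}

\section{Singularity for uniformly discrete semigroups}\label{sec6}

We now compare the two bounds. It remains to supply the number $L$ in Proposition \ref{upper},
which we do by a discrete length--area argument with the weight $e^{-r}$.
By \eqref{slow}, every path that crosses a long slab has a large total weight. The following lemma limits the weight
available near the geodesic.

\begin{lemma}\label{tube}
Assume that $S$ is uniformly discrete. There is $C_2>0$ such that, in the coordinates at any point of $\Sph^d$,
$$
\sum_{\substack{y \in S\\ 0 \leq \beta(y) \leq T,\ r(y) \leq R}} e^{-r(y)} \leq C_2\,Re^{(d-1)R}\,T
\qquad (R \in \N,\ T \geq 1).
$$
\end{lemma}

\begin{proof}
For integers $0 \leq j \leq T$ and $1 \leq s \leq R$, consider the elements $y \in S$ with
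$j \leq \beta(y) \leq j+1$ and $s-1 \leq r(y) \leq s$. The points $yo$ are within distance $s+1$ of $p_j$.
By \eqref{count}, these elements contribute at most $C_0e^{d(s+1)}e^{1-s}$ to the sum.
Summing over $j$ and $s$ gives the estimate.
\end{proof}

\begin{proof}[Proof of Theorem \ref{i-singular}]
Suppose that $\nu$ is not singular. Then it is absolutely continuous.

We first choose the parameters. For $R \in \N$, put $m=\lfloor e^R/R \rfloor$ and $k=\binom{m+d}{d}$.
Since $k \geq m^d/d!$ and the constants $C_1$, $C_2$, and $\theta$ depend only on $\mu$, we can fix $R$ so large that
\begin{equation}\label{choice}
k \geq 2C_1C_2\,Re^{(d-1)R} \qquad \text{and} \qquad \frac{\theta e^R}{3C_1}>m+d.
\end{equation}

Next we choose the geodesic and the pasts. By Proposition \ref{memory}, there is a sequence of values $T \to \infty$
along which $Z_{R,T}(\omega)/T \to 0$ almost surely. From now on, $T$ runs through this sequence.
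By Fubini's theorem, we can fix the point $\eta$ so that this convergence holds for almost every $\omega$,
and we work in the coordinates at this point.

Let $\Omega$ be the set of pasts $\omega$ for which this convergence holds, the conclusion of Proposition \ref{blowup} holds,
and $\xi(\omega) \neq 0,\infty$. It has full measure, as $\check \nu$ has no atoms.
The set $\Xi=\xi(\Omega)$ is dense in $\supp \check \nu$, and hence Zariski dense in $\R^d$.
We take $\omega_1,\ldots,\omega_k \in \Omega$ such that the points $\xi_i=\xi(\omega_i)$ are as in Proposition \ref{lower}.

Under the stereographic projection, the measure $|\zeta-\xi_i|^{-2d}d\sigma(\zeta)$ on $\Sph^d$ becomes a constant multiple of
the measure $\lambda_i=|\zeta-\xi_i|^{-2d}d\zeta$ on $\R^d$. Proposition \ref{blowup} therefore provides
elements $x_{i,l} \in \Gamma$ and numbers $c_{i,l}>0$ such that
\begin{equation}\label{starts}
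x_{i,l}S \subset S_{\omega_i}, \qquad x_{i,l}\,o \to \xi_i, \qquad c_{i,l}\,x_{i,l}\nu \to \lambda_i \qquad (l \to \infty),
\end{equation}
where the last convergence is in total variation on compact sets that omit $\xi_i$.
We fix $t \geq 0$ such that $D_{t-t_0}$ contains none of the points $\xi_i$.
After discarding finitely many $l$, we have $\beta(x_{i,l})<t$ for all $i$ and $l$.

We now verify the assumption of Proposition \ref{upper}. Consider $k$ pairwise disjoint self-avoiding paths that start at
$x_{1,l},\ldots,x_{k,l}$ and end in $\{\beta>T\}$. Let $V$ be the set of their vertices in $\{t \leq \beta \leq T\}$.
On each path, take the last vertex with $\beta<t$ and the first later vertex with $\beta>T$.
The vertices strictly between these two belong to $V$, and the steps that leave them increase $\beta$ by at least
$T-t-J$ in total. By \eqref{slow} and disjointness,
$$
\frac{k(T-t-J)}{C_1} \leq \sum_{y \in V} e^{-r(y)}.
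$$
By \eqref{starts}, the set $V$ is contained in $S_{\omega_1} \cup \cdots \cup S_{\omega_k}$.
We split the sum into the terms with $r(y) \leq R$ and $y \in S$, those with $r(y) \leq R$ and $y \notin S$,
and those with $r(y)>R$. Lemma \ref{tube} and the first inequality in \eqref{choice} yield
$$
\frac{k(T-t-J)}{C_1} \leq \frac{kT}{2C_1}+\sum_{i=1}^k Z_{R,T}(\omega_i)+e^{-R}\,\#V.
$$
The middle term on the right is $o(T)$ and does not depend on $l$.
Hence, for all sufficiently large $T$ and all $l$,
$$
\#V \geq L:=\frac{ke^RT}{3C_1}.
$$

Fix such a $T$, and take the functions $f_j$ of Proposition \ref{lower}.
We apply Proposition \ref{upper} to $x_{1,l},\ldots,x_{k,l}$, multiply by $c_{1,l} \cdots c_{k,l}$, and let $l \to \infty$.
By \eqref{starts}, the result is
$$
c\,e^{-k(m+d)T} \leq \Big|\det\Big(\int f_j\,d\lambda_i\Big)\Big|
\leq k!\,C^k \exp\Big(-\frac{\theta ke^RT}{3C_1}\Big) \prod_{i=1}^k \lambda_i(D_{t-t_0}).
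$$
The product on the right is finite and does not depend on $T$.
As $T \to \infty$, this contradicts the second inequality in \eqref{choice}.
\end{proof}

\section{The threshold for absolute continuity}\label{sec7}

The main theorem and its consequences are now obtained by putting the two parts together.

\begin{proof}[Proof of Theorem \ref{i-main}]
Suppose that $h \leq d\ell$ and that $\nu$ is not singular. Then $\nu$ is absolutely continuous, and
$h \leq \Lambda$ by Proposition \ref{standard} (1). Theorem \ref{i-discrete} shows that $S$ is uniformly discrete.
By Theorem \ref{i-singular}, $\nu$ is singular, which is a contradiction.
\end{proof}

\begin{proof}[Proof of Theorem \ref{i-criterion}]
Here $d=1$ and $\ell=2\chi$. If $h \leq 2\chi$, then $\nu$ is singular by Theorem \ref{i-main}.
If $h>2\chi$, then $\nu$ is absolutely continuous by Theorem \ref{known}.
The last assertion follows from the formula $\dim \nu=\min\{1,h/2\chi\}$ of \cite{HS}.
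\end{proof}

The results of \cite{AC} and \cite{HS} are used only in this last proof.
Finally, we record what Theorem \ref{i-discrete} gives in other semisimple groups.

\begin{corollary}\label{dense}
Let $\mu$ be a finitely supported Zariski dense probability measure on a connected linear semisimple Lie group,
and assume that $S$ is not uniformly discrete. This holds, for instance, if $\mu$ is symmetric and
$\Gamma$ is not discrete. If $h \leq \Lambda$, then the Furstenberg measure is singular.
\end{corollary}

\begin{proof}
By Theorem \ref{i-discrete}, $\nu$ is not absolutely continuous, and hence it is singular.
\end{proof}

\begin{remark}
We have proved Theorem \ref{i-singular} only for real hyperbolic spaces. The proof relies on the fact that the number
of Taylor coefficients of order at most $m$ grows like $m^d$, whereas the number of disjoint paths that fit in
a tube of radius $\log m$ is of order at most $m^{d-1}\log m$.
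We make no claim about uniformly discrete semigroups in other groups.
\end{remark}

\begin{thebibliography}{BQ2}

\bibitem[AC]{AC}
{\it Absolute continuity of Furstenberg measures and barycentric subdivision},
preprint (2026), arXiv:2612.37168.

\bibitem[BPS]{BPS}
B. B\'ar\'any, M. Pollicott and K. Simon,
{\it Stationary measures for projective transformations: the Blackwell and Furstenberg measures},
J. Stat. Phys. {\bf 148} (2012), 393--421.

\bibitem[Be]{Be}
T. B\'enard,
{\it Proof of the singularity conjecture for discrete subgroups of $\mathrm{SL}_2(\mathbb R)$},
preprint (2026), arXiv:2609.17506.

\bibitem[BQ1]{BQ1}
Y. Benoist and J.-F. Quint,
{\it Random walks on reductive groups},
Ergeb. Math. Grenzgeb. (3) vol. 62, Springer, 2016.

\bibitem[BQ2]{BQ2}
Y. Benoist and J.-F. Quint,
{\it On the regularity of stationary measures},
Israel J. Math. {\bf 226} (2018), 1--14.

\bibitem[Bog]{Bog}
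N. Bogachev,
{\it Singularity of harmonic measures for hyperbolic lattices},
preprint (2026), arXiv:2609.40357.

\bibitem[Bou]{Bou}
J. Bourgain,
{\it Finitely supported measures on $SL_2(\mathbb R)$ which are absolutely continuous at infinity},
Geometric aspects of functional analysis, Lecture Notes in Math. vol. 2050, pp. 133--141, Springer, 2012.

\bibitem[Br]{Br}
E. Breuillard,
{\it A strong Tits alternative},
preprint (2008), arXiv:0804.1395.

\bibitem[BG]{BG}
E. Breuillard and T. Gelander,
{\it Uniform independence in linear groups},
Invent. Math. {\bf 173} (2008), 225--263.

\bibitem[CG]{CG}
Y. Carri\`ere and \'E. Ghys,
{\it Relations d'\'equivalence moyennables sur les groupes de Lie},
C. R. Acad. Sci. Paris S\'er. I Math. {\bf 300} (1985), 677--680.

\bibitem[Fo]{Fo}
S. Fomin,
{\it Loop-erased walks and total positivity},
Trans. Amer. Math. Soc. {\bf 353} (2001), 3563--3583.

\bibitem[Fu]{Fu}
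H. Furstenberg,
{\it Random walks and discrete subgroups of Lie groups},
Advances in probability and related topics vol. 1, pp. 1--63, Dekker, 1971.

\bibitem[GL]{GL}
S. Gou\"ezel and S. P. Lalley,
{\it Random walks on co-compact Fuchsian groups},
Ann. Sci. \'Ec. Norm. Sup\'er. (4) {\bf 46} (2013), 129--173.

\bibitem[GLJ]{GLJ}
Y. Guivarc'h and Y. Le Jan,
{\it Asymptotic winding of the geodesic flow on modular surfaces and continued fractions},
Ann. Sci. \'Ecole Norm. Sup. (4) {\bf 26} (1993), 23--50.

\bibitem[HS]{HS}
M. Hochman and B. Solomyak,
{\it On the dimension of Furstenberg measure for $SL_2(\mathbb R)$ random matrix products},
Invent. Math. {\bf 210} (2017), 815--875.

\bibitem[KL]{KL}
V. A. Kaimanovich and V. Le Prince,
{\it Matrix random products with singular harmonic measure},
Geom. Dedicata {\bf 150} (2011), 257--279.

\bibitem[KV]{KV}
V. A. Kaimanovich and A. M. Vershik,
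{\it Random walks on discrete groups: boundary and entropy},
Ann. Probab. {\bf 11} (1983), 457--490.

\bibitem[Ki]{Ki}
S. Kittle,
{\it Absolutely continuous Furstenberg measures},
preprint (2023), arXiv:2305.05757.

\bibitem[KT]{KT}
P. Kosenko and G. Tiozzo,
{\it Singularity of harmonic measure for finitely supported random walks},
preprint (2026), arXiv:2609.19115.

\bibitem[LN]{LN}
K.-S. Lau and S.-M. Ngai,
{\it Multifractal measures and a weak separation condition},
Adv. Math. {\bf 141} (1999), 45--96.

\bibitem[Le]{Le}
F. Ledrappier,
{\it Une relation entre entropie, dimension et exposant pour certaines marches al\'eatoires},
C. R. Acad. Sci. Paris S\'er. I Math. {\bf 296} (1983), 369--372.

\bibitem[Sc]{Sc}
A. Schief,
{\it Separation properties for self-similar sets},
Proc. Amer. Math. Soc. {\bf 122} (1994), 111--115.

\bibitem[Z]{Z}
R. J. Zimmer,
{\it Amenable actions and dense subgroups of Lie groups},
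J. Funct. Anal. {\bf 72} (1987), 58--64.

\end{thebibliography}
\end{document}
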